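\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

{\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\newtheorem{remarks}[definition]{Remarks}
\newtheorem{examples}[definition]{Examples}}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
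\newcommand{\cD}{\mathcal{D}}
\newcommand{\Fock}{\mathfrak{F}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\src}{\mathsf{s}}
\newcommand{\tgt}{\mathsf{t}}
\newcommand{\Kt}{K^{\mathrm{top}}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\renewcommand\theenumi{\alph{enumi}}
\renewcommand\labelenumi{\rm\theenumi)}

\begin{center}
{\Large\bf The Baum--Connes assembly map of a singular foliation}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
We construct a Baum--Connes assembly map, with coefficients, for every singular foliation $(M,\cF)$ of a compact manifold. The analytic index factors through it, and it is the usual assembly map when the holonomy groupoid is a Hausdorff Lie groupoid. We prove that it is an isomorphism onto the $K$-theory of the full $C^*$-algebra whenever the holonomy groupoid has the Haagerup property in a Borel sense. This includes all amenable singular foliations.
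\end{abstract}

\section*{Introduction}

To a singular foliation $(M,\cF)$, Androulidakis and Skandalis attached
\begin{itemize}
\item a holonomy groupoid $H$ and a full $C^*$-algebra $C^*(M,\cF)$ \cite{AS1};
\item a longitudinal pseudodifferential calculus \cite{AS2};
\item an analytic index $\ind_a:K_*(C_0(\cF^*))\to K_*(C^*(M,\cF))$, which can be read off from an adiabatic deformation \cite{AS3}.
\end{itemize}
For a regular foliation, the analytic index is the first piece of the Baum--Connes assembly map \cite{BCH,Tu1}, which is meant to account for the whole of the $K$-theory. The main positive result is Tu's extension \cite{Tu2} of the Higson--Kasparov theorem \cite{HK}: the assembly map of a locally compact Hausdorff groupoid with the Haagerup property is an isomorphism.

Both the statement and the proof of that theorem use proper actions on locally compact spaces, whereas $H$ is in general neither locally compact nor locally Hausdorff. Two ways around this are known.
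\begin{itemize}
\item Androulidakis and Skandalis \cite{AS4} treat foliations which are ``nicely decomposable'' by Hausdorff Lie groupoids, under a further assumption on classifying spaces. They build an assembly map, which is an isomorphism when these Lie groupoids are amenable. They do not expect their construction to extend to all singular foliations.
\item Mohsen \cite{Mo} blows up $H$ into a locally compact, locally Hausdorff groupoid. This applies to every foliation, but it changes the $C^*$-algebra.
\end{itemize}

\bigskip Here we treat the general case. Below, $B$ is a $C^*$-algebra with an action of $H$ and $B\rtimes H$ is the full crossed product, so that $C(M)\rtimes H=C^*(M,\cF)$.

\begin{main}\label{A}
Let $(M,\cF)$ be any singular foliation of a compact manifold. There are homotopy invariant functors $\Kt_*(H;B)$ and a natural assembly map
$$\mu:\Kt_*(H;B)\longrightarrow K_*(B\rtimes H)$$
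with the following properties.
\begin{enumerate}
\item Every extension of $H$-algebras, and in particular every saturated open subset of $M$, gives a six-term exact sequence compatible with $\mu$.
\item There is a homomorphism $\ind_t:K_*(C_0(\cF^*))\to\Kt_*(H;C(M))$ such that $\ind_a=\mu\circ\ind_t$.
\item If $H$ is a Hausdorff Lie groupoid, then $\mu$ is naturally isomorphic to the classical assembly map with values in the full crossed product. The same holds over every closed saturated submanifold on which $H$ is a Hausdorff Lie groupoid.
\end{enumerate}
\end{main}

\begin{main}\label{B}
If $H$ has the Haagerup property {\rm(definition \ref{haag})}, then $\mu$ is an isomorphism for every $B$. This is the case when $H$ is amenable.
\end{main}

Theorem \ref{B} assumes no decomposition, no Lie groupoid defining $\cF$ and no separation property. In particular it applies to regular foliations with non-Hausdorff holonomy groupoid, which are outside the scope of \cite{Tu2}. The Haagerup property is expressed by a \emph{Borel} function of negative type, so it can be checked separately on the pieces of a finite saturated partition of $M$. This matters, because an amenable $H$ may carry no proper continuous function at all.

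\bigskip The idea of the definition is as follows. A class in $K_1(C^*(M,\cF))$ is represented by a compactly supported function on a bi-submersion, with values in the compact operators. A \emph{cycle} is a path $(f_t)$ of such functions for which the product $f_t(\gamma_1)\cdots f_t(\gamma_n)$ tends to $0$ whenever $\gamma_1\cdots\gamma_n$ lies outside a bounded subset of $H$ independent of $n$. No proper $H$-space is needed to state this. The condition combines Yu's localization algebras \cite{Yu} with the relations defining Cuntz's noncommutative simplicial complexes \cite{Cu}.

The proof of theorem \ref{B} has two ingredients. The first is a convexity argument, in the spirit of Renault \cite{Re}, which trades the Borel function for continuous, asymptotically equivariant data. The second is the Bott--Dirac operator of Higson and Kasparov \cite{HK}. As in Nishikawa's direct splitting method \cite{Ni}, we use it without factoring through a Dirac element.

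\bigskip The paper is divided into five sections.
\begin{enumerate}
\item Section 1 fixes an atlas and defines crossed products.
\item Section 2 constructs $\mu$ and proves parts a) and b) of theorem \ref{A}.
\item Section 3 discusses the Haagerup property and amenability, with examples.
\item Section 4 proves theorem \ref{B}.
\item Section 5 proves part c) of theorem \ref{A}. It does not use sections 3 and 4. Its scope for non-compact strata is explained in remark \ref{scope}.
\end{enumerate}

\paragraph{Conventions and notation}
\begin{enumerate}
\item The manifold $M$ is compact, and all bi-submersions are adapted to the path holonomy atlas. Source and target maps are written $\src$ and $\tgt$. We put $H^x=\tgt^{-1}(x)$, and $H_Y=\tgt^{-1}(Y)$ for $Y$ saturated.
\item As in \cite{AS4}, all crossed products are full, since the reduced ones are not exact \cite{HLS}.
\item Coefficient algebras are separable. We write $\cK$ for the compact operators and $B[0,1]$ for $C([0,1];B)$.
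\end{enumerate}

\tableofcontents

\section{Singular foliations and crossed products}

We recall what we need from \cite{AS1}, using an atlas in which computations look like those for a group action.

\subsection{An atlas of words}\label{atlas}

Let $X_1,\dots,X_m$ generate $\cF$. For $\xi\in\R^m$, let $x\cdot\xi$ be the image of $x$ under the time one flow of $\sum\xi_iX_i$. Since $[X_i,X_j]\in\cF$, differentiating the flow in $\xi$ gives
\begin{equation}\label{duhamel}
\partial_{\xi_j}(x\cdot\xi)=\sum_i a_{ij}(x,\xi)\,X_i(x\cdot\xi),
\end{equation}
where the matrix $a$ is smooth and $a(x,0)=1$. After rescaling the $X_i$, we may assume that $a$ is invertible on $U=M\times\bB$, where $\bB$ is the open unit ball. Put $\tgt(x,\xi)=x$ and $\src(x,\xi)=x\cdot\xi$. By (\ref{duhamel}) and the symmetry $(x,\xi)\mapsto(x\cdot\xi,-\xi)$, $U$ is a bi-submersion. It generates the path holonomy atlas.

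Let $\W=\coprod_{n\ge1}\bB^n$ be the semigroup of words, with Lebesgue measure and with the involution $(\xi_1,\dots,\xi_n)^*=(-\xi_n,\dots,-\xi_1)$. It acts on $M$ on the right. The disjoint union of the compositions $U\circ\dots\circ U$ is $\cU=M\times\W$. Let $q:\cU\to H$ be the quotient map. We use the following facts. The first three are from \cite[\S\S2--4]{AS1}, and the last is Debord's theorem \cite{De2}.
\begin{enumerate}
\item Two points of bi-submersions have the same image in $H$ if and only if a locally defined morphism sends one to the other. Hence $q^{-1}(q(O))$ is open for every open $O\subset\cU$.
\item We have $q(x,ww')=q(x,w)q(x\cdot w,w')$, $q(x,w)^{-1}=q(x\cdot w,w^*)$, $q(x,0)=1_x$, and $q(x,\xi)=q(x,(\xi/n,\dots,\xi/n))$ with $n$ letters.
\item Every point of a bi-submersion $V$ lies in the image of a submersive morphism $V'\to V$, where $V'$ also has a submersive morphism to $\cU$.
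\item Each $H^x$ is a manifold. For every bi-submersion $V$, the map $V^x\to H^x$ is a submersion, and it is a local diffeomorphism at the points where $V$ is minimal.
\end{enumerate}

The \emph{length} $|\gamma|$ of $\gamma\in H$ is the least $n$ with $\gamma\in q(M\times\bB^n)$. By a), the function $|q(\cdot)|$ is upper semicontinuous on $\cU$.

\subsection{Crossed products}

\begin{definition}[cf.\ \cite{AS4}]
An \emph{$H$-algebra} is a $C(M)$-algebra $B$ with a pointwise norm continuous action $\alpha$ of $\W$ by automorphisms, such that $\alpha_w$ induces isomorphisms $B_{x\cdot w}\to B_x$ which depend only on $q(x,w)$. It is \emph{supported on $Y$} if $B_x=0$ for $x\notin Y$.
\end{definition}

The space $C_c(\W;B)$ is a $*$-algebra for
$$(fg)(w)=\sum_{w=w'w''}f(w')\,\alpha_{w'}(g(w'')),\qquad f^*(w)=\alpha_w(f(w^*))^*.$$
Lebesgue measure identifies it with $C_c(\cU;\tgt^*B\otimes\Omega^{1/2})$. Let $I_B$ be the ideal spanned by the elements $p_!(g)-p'_!(g)$, where $p,p':V\to\cU$ are submersive morphisms, $g\in C_c(V;\tgt^*B\otimes\Omega^{1/2})$, and $p_!$ is integration along the fibres. Let $\|f\|_1$ be the infimum of the $L^1$-norms \cite[\S4.4]{AS1} of the continuous compactly supported majorants of $(x,w)\mapsto\|f(w)_x\|$. On functions supported in a given compact set, it is dominated by the sup norm.

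The \emph{crossed product} $B\rtimes H$ is the Hausdorff completion of $C_c(\W;B)$ for the $*$-representations which vanish on $I_B$ and are bounded by $\|\cdot\|_1$. We write $Q:C_c(\W;B)\to B\rtimes H$ for the canonical map. By construction $C(M)\rtimes H=C^*(M,\cF)$.

As for groups, this functor commutes with tensor products by nuclear algebras with trivial action, and it is exact. Indeed, let $J$ be an invariant ideal of $B$ with approximate unit $(e_i)$. Nondegenerate representations of $J\rtimes H$ extend to $B\rtimes H$. The generators of $I_{B/J}$ lift to $I_B$. Finally, $\|(1-e_i)f\|_1$ tends to the norm of the image of $f$ in $C_c(\W;B/J)$.

\section{The assembly map}

\subsection{Cycles}

Let $\cP(B)$ be the $*$-algebra of bounded continuous maps $(t,w)\mapsto f_t(w)$ from $[0,\infty)\times\W$ to $B\otimes\cK$ which vanish for $w$ outside a compact set independent of $t$. We say that $f$ is \emph{null} if $\sup_w\|f_t(w)\|\to0$ as $t\to\infty$. The map $Q$ sends $\cP(B)$ to
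$$\cQ(B)=C_b([0,\infty);(B\rtimes H)\otimes\cK)\,/\,C_0([0,\infty);(B\rtimes H)\otimes\cK).$$
For $f^1,\dots,f^n\in\cP(B)$, consider the \emph{product of values}
\begin{equation}\label{prod}
\Pi_t(w_1,\dots,w_n)=f^1_t(w_1)\;\alpha_{w_1}\big(f^2_t(w_2)\big)\cdots\alpha_{w_1\cdots w_{n-1}}\big(f^n_t(w_n)\big).
\end{equation}

\begin{definition}
\begin{enumerate}
\item A subset $\Sigma\subset\cP(B)$ is \emph{$r$-proper} if, for all $n$ and all $f^1,\dots,f^n\in\Sigma\cup\Sigma^*$,
$$\lim_{t\to\infty}\ \sup\big\{\|\Pi_t(w_1,\dots,w_n)_x\|\ ;\ |q(x,w_1\cdots w_n)|\ge r\big\}=0.$$
It is \emph{proper} if it is $r$-proper for some $r$.
\item A \emph{precycle} over $B$ is an $f\in\cP(B)$ such that $1+Q(f)$ is invertible in the unitization of $\cQ(B)$. It is a \emph{cycle} if $\{f\}$ is proper.
\item A \emph{homotopy} of (pre)cycles is a (pre)cycle over $B[0,1]$. We let $\Kt_1(H;B)$ be the set of homotopy classes of cycles, with the direct sum as addition. We put $\Kt_0(H;B)=\Kt_1(H;C_0(\R)\otimes B)$.
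\item The \emph{assembly map} is given by $\mu[f]=[1+Q(f_t)]$, for $t$ large.
\end{enumerate}
\end{definition}

These objects are clearly functorial in $B$ and homotopy invariant.

\begin{remarks}\label{rems}
\begin{enumerate}
\item Adding a null element to a cycle does not change its class.

\item If $\Sigma$ is proper, so is the set of matrices over the $*$-algebra $\langle\Sigma\rangle$ which it generates. A path of invertibles over the closure of $\langle\Sigma\rangle$ in $\cQ(B)$ can be approximated by a piecewise linear path over $\langle\Sigma\rangle$. So the group $K_1$ of this closure maps additively to $\Kt_1(H;B)$. In particular $\Kt_1(H;B)$ is an abelian group, with $-[f]=[f^*]$.

\item Let $S$ be an isometric multiplier of $B\otimes\cK$, not necessarily invariant. If $f$ is a cycle, so is $w\mapsto Sf(w)\alpha_w(S^*)$, because the inner factors cancel in (\ref{prod}). It is homotopic to $f$, since the isometries are strictly path connected.

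Let $E$ be a countably generated equivariant Hilbert $B$-module. By Kasparov's stabilization theorem, it follows that $B\to\cK(E\oplus B)$ induces an isomorphism on $\Kt$. This gives a natural map $\Kt_*(H;\cK(E))\to\Kt_*(H;B)$.

\item Cycles can be defined in the same way on any bi-submersion. Along a submersive morphism we can push a cycle forward. We can also lift it, by multiplying its pull-back by a compactly supported fibre density which has total mass $1$ over the support. Neither operation changes $Q(f_t)$. The new values are integrals, with bounded weights, of old values taken over the same point of $H$. So the old and the new cycle together form a proper set, and the segment between them is a homotopy. By \S\ref{atlas}.c), and since two choices of generators give comparable lengths, $\Kt$ and $\mu$ do not depend on the $X_i$.
\end{enumerate}
\end{remarks}

Without the properness condition, one gets the right hand side of the assembly map.

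\begin{lemma}\label{pre}
The map $f\mapsto[1+Q(f_t)]$ is a bijection from the homotopy classes of precycles onto $K_1(B\rtimes H)$.
\end{lemma}
\begin{proof}
Choose $t_0$ such that $1+Q(f_t)$ is invertible for $t\ge t_0$. The families $f_{\theta t_0+t}$ and $f_{t_0+\theta t}$, for $\theta\in[0,1]$, join $f$ to the constant precycle $f_{t_0}$. For constant precycles the statement follows from the density of the range of $Q$.
\end{proof}

\subsection{Exact sequences}

An \emph{asymptotic morphism} \cite{CH} between $H$-algebras is a continuous map $\varphi=(\varphi_\tau):B\to C_b([0,\infty);B')$ such that
\begin{itemize}
\item $\|\varphi(b)\|\le2\|b\|$, and $\varphi$ is a $C(M)$-linear $*$-homomorphism modulo $C_0([0,\infty);B')$;
\item $\varphi_\tau(\alpha_wb)-\alpha_w\varphi_\tau(b)\to0$, uniformly for $w$ in compact sets.
\end{itemize}
By the Bartle--Graves theorem it is enough to give $\varphi$ modulo $C_0$. We extend it to $B\otimes\cK$ without comment. The pairs $(b,g)$ with $g-\varphi(b)\in C_0$ form an $H$-algebra $B_\varphi$, with evaluations $\ev_\tau:B_\varphi\to B'$ and an exact sequence
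\begin{equation}\label{ext}
0\to C_0([0,\infty);B')\to B_\varphi\to B\to0.
\end{equation}

\begin{lemma}\label{asym}
Let $f$ be a precycle over $B$. If the continuous function $\tau(t)$ grows fast enough, then $f'_t=\varphi_{\tau(t)}\circ f_t$ is a precycle over $B'$, and its products of values satisfy $\Pi'_t-\varphi_{\tau(t)}(\Pi_t)\to0$ uniformly. If moreover $f$ is $r$-proper, so is $f'$.
\end{lemma}
\begin{proof}
By exactness, $\limsup_\tau\|\ev_\tau(a)\|$ is at most the norm of the image of $a$ in $B\rtimes H$, for all $a\in B_\varphi\rtimes H$. Choose $g\in\langle f\rangle$ such that $Q(f+g+fg)$ and $Q(f+g+gf)$ have norm $<1/2$ in $\cQ(B)$. For $t$ in a given interval $[j,j+1]$ with $j$ large, the same bounds then hold for $\varphi_\tau\circ f_t$ and $\varphi_\tau\circ g_t$ once $\tau$ is large. This gives the first assertion. The second follows from asymptotic multiplicativity and equivariance.

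Now consider a product of $n$ values for $t\in[j,j+1]$. The set $\Delta$ of all $(t,w_1,\dots,w_n,x)$ with $|q(x,w_1\cdots w_n)|\ge r$ is closed. Suppose that the fibre norms of $\Pi$ are $<\delta$ on $\Delta$. They are upper semicontinuous, so there is a continuous scalar function $\chi$, equal to $1$ on $\Delta$, with $\|\chi\Pi\|\le\delta$. By asymptotic $C(M)$-linearity, $\limsup_\tau\|\chi\,\varphi_\tau(\Pi)\|\le\delta$. It remains to choose $\tau(t)$ on $[j,j+1]$ so large that these estimates hold up to $1/j$ for all $n\le j$.
\end{proof}

\begin{theorem}\label{exact}
An exact sequence $0\to J\to B\stackrel{\pi}{\to}B/J\to0$ of $H$-algebras gives a natural six-term exact sequence in $\Kt_*(H;\cdot)$, compatible with $\mu$.
\end{theorem}
\begin{proof}
It is enough to prove exactness at $\Kt_1(H;B)$. The mapping cone argument and Cuntz's proof of Bott periodicity then apply, as they do to any stable, half exact homotopy functor \cite[\S\S21--22]{Bl}, and they respect natural transformations.

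Let $f$ be a cycle over $B$, and let a homotopy from $\pi(f)$ to $0$ be given. Together they form a cycle over the mapping cone
$$C_\pi=C_0([0,1);B)/C_0((0,1);J),$$
because the inclusion $C_\pi\subset B\oplus(B/J)[0,1]$ is injective on fibres and on crossed products. By Kasparov's convexity argument \cite[1.4]{Ka}, $J$ has a continuous approximate unit $(e_\tau)$ which is quasicentral in $B$ and asymptotically invariant, uniformly on compact subsets of $\W$. The formula
$$h\otimes b\longmapsto\Big(\theta\mapsto h\big(\theta(1-e_\tau)\big)\,b\Big)$$
defines an asymptotic morphism from $C_0([0,1))\otimes B$ to $B[0,1]$. It vanishes on $C_0((0,1);J)$, so it descends to $C_\pi$. At $\theta=0$ it is the projection $C_\pi\to B$, and at $\theta=1$ it takes values in $J$. Up to null elements, lemma \ref{asym} therefore gives a homotopy from $f$ to a cycle over $J$.
\end{proof}

\subsection{The analytic index}

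\begin{proposition}\label{index}
There is a homomorphism $\ind_t:K_*(C_0(\cF^*))\to\Kt_*(H;C(M))$ with $\mu\circ\ind_t=\ind_a$.
\end{proposition}
\begin{proof}
We treat $K_1$; for $K_0$, tensor everything with $C_0(\R)$. The generators embed $\cF^*$ as a closed subset of $M\times(\R^m)^*$. Every class is represented by an invertible function $1+\hat g|_{\cF^*}$, where $\hat g$ is the fibrewise Fourier transform of some $g\in C_c^\infty(M\times\R^m;\cK)$. Put $g_\beta(x,\xi)=\beta^{-m}g(x,\xi/\beta)$. This family is a smooth section on the deformation to the normal cone $D(U,M)$. By \cite[\S3.3 and theorem 4.1]{AS3}, the elements $1+Q(g_\beta)$ are uniformly invertible for small $\beta>0$ and represent $\ind_a[1+\hat g]$.

The functions $g_\beta$ are not uniformly bounded. We correct this by conjugating with an isometry. By (\ref{duhamel}), the $X_i$ lift through $\src$ to vector fields on $U$ tangent to the fibres of $\tgt$. Their flows define, near the zero section, a morphism $U\circ U\to U$ of the form
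$$(x,\xi,\eta)\mapsto\big(x,\ \xi+\eta+O(|\xi|^2+|\eta|^2)\big).$$
Hence, for small $\eta,\xi,\eta'$, we have $q(x,(\eta,\xi,-\eta'))=q(x,\zeta)$, where $\zeta$ is smooth and equals $\eta+\xi-\eta'$ up to second order terms.

Let $V_\eta$ be the unitary multiplier of $C^*(M,\cF)$ given by the bisection $M\times\{\eta\}$. Let $c\in C_c^\infty(\R^m)$ be real, supported near $0$, with $\int c^2=1$. Then $S=(c(\eta)V_\eta)_\eta$ is an isometry from $C^*(M,\cF)$ to $L^2(\R^m)\otimes C^*(M,\cF)$. Changing the variable $\xi$ to $\zeta$, we find $SQ(g_\beta)S^*=Q(G_\beta)$, where $G_\beta(\zeta)_x$ is the operator on $L^2(\R^m)$ with kernel
$$c(\eta)\,c(\eta')\,g_\beta\big(x\cdot\eta,\ \xi(x,\zeta,\eta,\eta')\big)\,j(x,\zeta,\eta,\eta').$$
Here $j$ is a smooth Jacobian factor independent of $\beta$. The maps $\eta\mapsto\xi$ and $\eta'\mapsto\xi$ are $C^1$-close to isometries. So the Schur test bounds $\|G_\beta(\zeta)\|$ independently of $\beta$.

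A product of $n$ values of $G_\beta$ and $G_\beta^*$ vanishes at $x$ unless
$$q(x,\zeta_1\cdots\zeta_n)=q(x,(\eta,\xi_1,\dots,\xi_n,-\eta'))$$
for some $\xi_i=O(\beta)$ and $\eta,\eta'\in\supp c$. For small $\beta$ this arrow has length at most $3$. So $t\mapsto G_{1/(t+t_0)}$ is a cycle, which $\mu$ sends to $\ind_a[1+\hat g]$. The construction is linear in $g$. It thus respects direct sums and piecewise linear homotopies, and defines $\ind_t$.
\end{proof}

\section{The Haagerup property}

\subsection{Definition}

A function $\psi$ on $H_Y$ is \emph{Borel} if $\psi\circ q$ is Borel. It is \emph{of negative type} if, on each $H^x$, the kernel $\psi(\gamma^{-1}\gamma')$ has the form $\|b(\gamma)-b(\gamma')\|^2$ for some map $b$ into a real Hilbert space.

\begin{definition}\label{haag}
Let $Y\subset M$ be a saturated Borel set. We say that $H_Y$ has the \emph{Haagerup property} if it carries a Borel function $\psi$ of negative type such that
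$$\lim_{\xi\to0}\ \sup_{x\in Y}\psi(q(x,\xi))=0\qquad\hbox{and}\qquad\lim_{r\to\infty}\ \inf_{|\gamma|\ge r}\psi(\gamma)=\infty.$$
\end{definition}

By \S\ref{atlas}.a) this does not depend on the generators. Since $\psi^{1/2}$ is subadditive, $\psi$ is bounded on sets of bounded length. The property passes to finite unions of saturated Borel sets. If $H$ is a Hausdorff Lie groupoid, a proper continuous function of negative type, as in \cite{Tu2}, satisfies both conditions.

\subsection{From Borel maps to continuous maps}

\begin{lemma}\label{minimax}
Let $Y\subset M$ be closed and saturated, let $C\subset\W$ be compact, and let $\mathcal C$ be a separable convex subset of a normed space. Let $\Phi:Y\times C\times\mathcal C^2\to[0,\infty)$ be bounded, upper semicontinuous, and convex on $\mathcal C^2$. For $\sigma:Y\to\mathcal C$, put
$$\Phi_\sigma(x,w)=\Phi(x,w,\sigma(x),\sigma(x\cdot w)).$$
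If $\Phi_{\sigma_n}\to0$ pointwise for some Borel maps $\sigma_n$, then there are continuous maps $\sigma$ with $\sup\Phi_\sigma$ arbitrarily small.
\end{lemma}
\begin{proof}
Let $\nu$ be a probability measure on $Y\times C$. Then $\int\Phi_{\sigma_n}d\nu\to0$. Consider the images of $\nu$ in $Y$ under $\src$ and $\tgt$. By the theorems of Lusin and Dugundji, $\sigma_n$ agrees with a continuous map $Y\to\mathcal C$ outside a set which is arbitrarily small for both images. Hence $\inf_\sigma\int\Phi_\sigma\,d\nu=0$, where $\sigma$ runs over the continuous maps.

This integral is convex in $\sigma$. It is affine and upper semicontinuous in $\nu$, which runs over a compact convex set. Ky Fan's minimax theorem \cite{Fan} gives
$$\inf_\sigma\sup\Phi_\sigma=\inf_\sigma\max_\nu\int\Phi_\sigma\,d\nu=\max_\nu\inf_\sigma\int\Phi_\sigma\,d\nu=0.\qedhere$$
\end{proof}

\subsection{Amenable foliations}

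Let $\Prob\subset L^1(\W)$ be the set of probability densities. For $p\in\Prob$, let $p^x$ be its image on $H^x$ under $q(x,\cdot)$. Using the total variation norm, put
$$d(x,w,p,p')=\big\|\,q(x,w)\,p'^{\,x\cdot w}-p^x\big\|.$$
Following \cite{Re}, we call $H_Y$ \emph{amenable} if there are Borel maps $p_n:Y\to\Prob$ such that $d(x,w,p_n(x),p_n(x\cdot w))\to0$ for every $(x,w)\in Y\times\W$. No uniformity is required, so this property passes to countable unions of saturated Borel sets.

\begin{lemma}
The function $d$ is upper semicontinuous.
\end{lemma}
\begin{proof}
It is Lipschitz in $(p,p')$, so we fix $p,p'$ and let $(x_n,w_n)\to(x,w)$. Choose Borel functions $\phi_n:H^{x_n}\to[-1,1]$ with
\begin{equation}\label{tv}
d(x_n,w_n,p,p')=\int\big[\phi_n(q(x_n,w_nv))\,p'(v)-\phi_n(q(x_n,v))\,p(v)\big]\,dv.
\end{equation}
By \S\ref{atlas}.d), we can cover $H^x$ by countably many charts $V_j^x$, where each $V_j$ is a bi-submersion which is the product of a neighbourhood of $x$ with a ball. After extracting a subsequence, the pull-backs of $\phi_n$ to the balls $V_j^{x_n}$ converge weakly$^*$ in $L^\infty$, to functions $\phi^{j}$.

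Such convergence is preserved under composition with maps which converge in $C^1$ to a submersion, because the images of a fixed density then converge in $L^1$. Applied to local morphisms $V_j\to V_{j'}$, this shows that the $\phi^{j}$ glue to a function $\phi$ in the unit ball of $L^\infty(H^x)$. Applied to local morphisms $\cU\to V_j$, it shows that the right hand side of (\ref{tv}) converges to the same expression for $(\phi,x,w)$. That is at most $d(x,w,p,p')$.
\end{proof}

\begin{proposition}\label{amen}
If $Y$ is closed and $H_Y$ is amenable, then $H_Y$ has the Haagerup property.
\end{proposition}
\begin{proof}
Lemma \ref{minimax} gives continuous maps $p_j:Y\to\Prob$ such that
$$\psi_j(q(x,w)):=d(x,w,p_j(x),p_j(x\cdot w))$$
is at most $2^{-j}$ when $w$ is a letter of norm $\le1/2$. By truncation we may assume that, for each $j$, the $p_j(x)$ are supported in one compact set.

Each $\psi_j$ is of negative type, since it comes from an $L^1$ distance. It satisfies $\psi_j(\gamma)\le2^{1-j}|\gamma|$, and $\psi_j(\gamma)=2$ when $|\gamma|$ is large. Also $\psi_j\circ q$ is upper semicontinuous and vanishes on the compact set $Y\times\{0\}$, so it tends to $0$ uniformly near that set. Thus $\psi=\sum\psi_j$ has the required properties.
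\end{proof}

\begin{examples}\label{exs}
\begin{enumerate}
\item A foliation defined by an amenable Lie groupoid $\mathcal G$ with connected fibres is amenable. Indeed, take for $X_i$ the anchors of generators of the algebroid. Then $q$ factors through a surjective submersion $\cU\to\mathcal G$, along which almost invariant densities lift. This covers all actions of connected amenable Lie groups.
\item The nicely decomposable foliations with amenable groupoids of \cite{AS4} are amenable, by the same lifting on each stratum.
\item Let $SL(2,\R)$ act on $\R P^2=\{0\}\cup(\R^2\setminus\{0\})\cup\R P^1$. Over $0$, $H$ is $SL(2,\R)$, which has the Haagerup property. Over $\R^2\setminus\{0\}$ it is the pair groupoid, and we can take $\psi(x,y)=(\log|x|-\log|y|)^2$. Over $\R P^1$ it is amenable. So $H$ has the Haagerup property, although it is not amenable.
\end{enumerate}
\end{examples}

\section{The isomorphism theorem}

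In this section $Y\subset M$ is closed and saturated, and $\psi$ is a function on $H_Y$ as in definition \ref{haag}. We put $\rho(r)=\min\big(r,\inf_{|\gamma|\ge r}\psi(\gamma)\big)$.

\subsection{A space of kernels}

For $x\in Y$ and $v,v'\in\W$, put
$$\kappa_x(v,v')=\psi\big(q(x,v)^{-1}q(x,v')\big),\qquad\delta(v,v')=\sup_{x\in Y}\kappa_x(v,v')^{1/2}.$$
Then $\delta$ is a finite, left invariant pseudometric on $\W$. It vanishes on the pairs $(ww^*v,v)$ and $(v0,v)$. It is also continuous. Indeed, by \S\ref{atlas}.a) and compactness, if $v'$ is close to $v$ then $q(x,v)^{-1}q(x,v')\in q(M\times\varepsilon\bB)$ for all $x$.

Let $\cN$ be the set of kernels $\kappa$ of negative type on $\W$ such that $\kappa\le\delta^2$. By Ascoli's theorem it is a compact convex set. Its topology comes from a norm $\|\cdot\|$, given by a weighted sum of the values at countably many pairs. The semigroup $\W$ acts on it by $(\kappa\cdot w)(v,v')=\kappa(wv,wv')$. The map $x\mapsto\kappa_x$ is Borel and equivariant, and its graph lies in the invariant set
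$$Z=\{(x,\kappa)\in Y\times\cN\ ;\ \kappa(v,v')=0\hbox{ whenever }q(x,v)=q(x,v')\}.$$

Let $(x_0,\kappa_0)\notin Z$, as witnessed by $v$ and $v'$. A local morphism gives a continuous map $x\mapsto v'(x)$ near $x_0$, with $v'(x_0)=v'$ and $q(x,v)=q(x,v'(x))$. For a bump function $\chi$, the function $\chi(x)\kappa(v,v'(x))$ vanishes on $Z$ and is positive at $(x_0,\kappa_0)$. A convergent sum of countably many such functions is a continuous function $\zeta\ge0$ on $Y\times\cN$, affine in $\kappa$, whose zero set is $Z$. In particular $Z$ is compact.

If $B$ is an $H$-algebra supported on $Y$, then so is $B_Z=B\otimes_{C(Y)}C(Z)$.

\begin{proposition}\label{kernels}
\begin{enumerate}
\item There is a continuous path of continuous maps $\sigma_\tau:Y\to\cN$ such that $b\otimes h\mapsto(h\circ\sigma_\tau)b$, for $h\in C(\cN)$, defines an asymptotic morphism $\sigma^*$ from $B_Z$ to $B$. Moreover, uniformly on compact subsets of $Y\times\W$,
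\begin{equation}\label{lower}
\sigma_\tau(x)(0,w)\ge\rho(|q(x,w)|)-o(1).
\end{equation}
\item There are affine isometries $A(\kappa,w)$ of the real Hilbert space $\cH=\ell^2$, pointwise continuous in $(\kappa,w)\in\cN\times\W$, such that
$$A(\kappa,ww')=A(\kappa,w)A(\kappa\cdot w,w'),\qquad\|A(\kappa,w)0\|^2=\kappa(0,w).$$
For $(x,\kappa)\in Z$, the isometry $A(\kappa,w)$ depends only on $\kappa$ and $q(x,w)$.
\end{enumerate}
\end{proposition}
\begin{proof}
\begin{enumerate}
\item Apply lemma \ref{minimax}, on an exhausting sequence of compact subsets of $\W$, to
$$\Phi(x,w,\kappa,\kappa')=\|\kappa\cdot w-\kappa'\|+\zeta(x,\kappa)+\big(\rho(|q(x,w)|)-\kappa(0,w)\big)_+ .$$
This function vanishes along the Borel map $x\mapsto\kappa_x$. Interpolating linearly, we get a path $\sigma_\tau$ with $\Phi_{\sigma_\tau}\to0$ uniformly on compact sets. The first term shows that the homomorphisms $B\otimes C(\cN)\to B$ are asymptotically equivariant. The second shows that they asymptotically vanish on the ideal generated by $\zeta$, whose quotient is $B_Z$. The third gives (\ref{lower}).

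\item Let $\cH_\kappa$ be the real Hilbert space spanned by vectors $b_\kappa(v)$ with $b_\kappa(0)=0$ and $\|b_\kappa(v)-b_\kappa(v')\|^2=\kappa(v,v')$. These spaces form a separable continuous field over $\cN$. The rule $b_{\kappa\cdot w}(v)\mapsto b_\kappa(wv)$ defines an affine isometry $\cH_{\kappa\cdot w}\to\cH_\kappa$. It is onto, because $b_\kappa(ww^*v)=b_\kappa(v)$. If $(x,\kappa)\in Z$ and $q(x,w)=q(x,w')$, then $b_\kappa(wv)=b_\kappa(w'v)$ for all $v$. Extend these isometries by the identity to $\cH_\kappa\oplus\ell^2$. This field is trivial by the stabilization theorem.\qedhere
\end{enumerate}
\end{proof}

\subsection{The Bott--Dirac operator}

We use the operator of \cite{HK}, written on the Fock space $\Fock=\mathrm{Sym}(\cH_\C)\otimes\Lambda(\cH_\C)$. Let $\epsilon$ be the grading of the exterior algebra. For $v\in\cH$, let $a(v)$ and $\iota(v)$ be the annihilation operators on the two factors. Put $\cl(v)=\iota(v)+\iota(v)^*$, so that $\cl(v)^2=\|v\|^2$. For a self-adjoint operator $T$ on $\cH$, put
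$$D_T=\sum_i\big(a(e_i)\otimes\iota(Te_i)^*+a(e_i)^*\otimes\iota(Te_i)\big),$$
where $(e_i)$ is an orthonormal basis in the domain of $T$. This operator is odd, and it is essentially self-adjoint on the algebraic Fock space over that domain. The commutation relations show that $D_T^2$ is the second quantization $d\Gamma(T^2)$. If $T\ge1$, it follows that:
\begin{itemize}
\item the kernel of $D_T$ is the vacuum line, and $|D_T|\ge1$ on its complement;
\item $D_T$ has compact resolvent if $T$ does;
\item $\|D_R\,\xi\|\le\|R\|\,\|D_T\xi\|$ for every bounded self-adjoint $R$.
\end{itemize}

For $\beta\ge0$, an affine isometry $g:v\mapsto Ov+b$ acts on $\Fock$ by
$$U_\beta(g)=e^{\beta(a(b)^*-a(b))}\,\Gamma(O).$$
This is an even unitary representation, strongly continuous in $(\beta,g)$. When $b$ is in the domain of $T'=OTO^{-1}$, we have
\begin{equation}\label{conj}
U_\beta(g)\,D_T\,U_\beta(g)^*=D_{T'}-\beta\,\cl(T'b).
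\end{equation}

Call a set of isometries \emph{small} if it is contained in $A(\cN\times C)$ for some compact $C\subset\W$. Take an exhausting sequence of small sets. By quasicentrality, there are convex combinations $E_j$ of the projections onto $\mathrm{span}(e_1,\dots,e_n)$, $n\ge j$, such that $\|[E_j,O]\|$ and $\|(1-E_j)b\|$ are at most $2^{-j}$ on the $j$-th set. Put $T_0=\sum_j(1-E_j)$. This operator is diagonal and positive, with compact resolvent. Both $R_O=OT_0O^{-1}-T_0$ and $T_0b$ are uniformly bounded on small sets. For $0<h\le1$, put
$$T_h=1+hT_0,\qquad\cD_h=hD_{T_h}.$$

\begin{lemma}\label{bott}
The following limits hold as $h\to0$, uniformly for $\lambda\in[0,1]$, for $\eta>0$, and for isometries in a small set. We write $\phi^g=U_{\lambda/h}(g)\,\phi(\cD_h)\,U_{\lambda/h}(g)^*$.
\begin{enumerate}
\item For $\phi\in C_0(\R)$, we have $\|\phi^g-\phi(\cD_h-\lambda\,\cl(g0))\|\to0$ and $\|[U_0(g),\phi(\eta D_{T_h})]\|\to0$.
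\item If $\phi_0,\dots,\phi_n$ are supported in $[-1,1]$ and $\lambda\|g_n0\|\ge4$, then
$$\|\phi_0(\cD_h)\,\phi_1^{g_1}\cdots\phi_n^{g_n}\|\to0.$$
\end{enumerate}
\end{lemma}
\begin{proof}
\begin{enumerate}
\item By (\ref{conj}), the conjugate of $\cD_h$ differs from $\cD_h-\lambda\,\cl(b)$ by
$$h^2D_{R_O}-\lambda h\,\cl(T_0b+R_Ob).$$
On a vector $\xi$, this has norm $O(h)(\|\cD_h\xi\|+\|\xi\|)$. So the resolvents at $\pm i$ differ by $O(h)$, and the claim follows by density. In the second statement the perturbation is $h\eta D_{R_O}$, which is bounded by $O(h)\|\eta D_{T_h}\xi\|$.

\item For finitely supported $v$ we have $[\cD_h^2,\cl(v)]=h^2(\iota(T_h^2v)^*-\iota(T_h^2v))$, which tends to $0$ in norm. Choose an even function $\chi$, supported in $[-2,2]$ and equal to $1$ on $[-1,1]$, and put $X=\chi(\cD_h)$. By density, $[X,\cl(v)]\to0$ uniformly for $v$ in compact subsets of $\cH$. So $X$ asymptotically commutes with $\cD^v=\cD_h-\cl(v)$, hence with $\phi(\cD^v)$, and by a) with each $\phi_j^{g_j}$.

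Since $\phi_0(\cD_h)=\phi_0(\cD_h)X$, it is enough to show that $N=X\phi_n(\cD^v)$ tends to $0$ when $\|v\|\ge4$. The support conditions give $\|\cD_hN\|\le2\|N\|$ and $\|\cD^vN\|\le\|N\|+o(1)$. Therefore
$$4\|N\|\le\|\cl(v)N\|\le3\|N\|+o(1).\qedhere$$
\end{enumerate}
\end{proof}

Let $\vartheta$ be an odd continuous function equal to $\pi$ on $[1,\infty)$. For an odd self-adjoint operator $D$, put
$$P(D)=\tfrac12\big(1+\epsilon\cos\vartheta(D)+\sin\vartheta(D)\big),\qquad P_\infty=\tfrac12(1-\epsilon),\qquad k(D)=P(D)-P_\infty.$$
Then $P(D)$ is a projection, and $k(D)=\phi(D)+\epsilon\phi'(D)$ for two functions $\phi,\phi'$ supported in $[-1,1]$. The operator $k(D_{T_h})$ is the projection $p_0$ onto the vacuum.

\subsection{Turning precycles into cycles}

\begin{proposition}\label{key}
Let $B$ be supported on $Y$ and let $f$ be a precycle over $B$. There is a homotopy of precycles $\tilde f$ from $f\otimes p_0$ to a cycle. Given finitely many surjective morphisms $\pi:B\to B'$ such that $\pi(f)$ is a cycle, we can arrange that each $\pi(\tilde f)$ is a homotopy of cycles.
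\end{proposition}
\begin{proof}
Let $L$ bound $\|Q(f_t)\|$ and $\|(1+Q(f_t))^{-1}\|$ for large $t$. Let $\varepsilon>0$ be small in terms of $L$. Choose $f'\in\langle f\rangle$ such that $1+Q(f'_t)$ is within $\varepsilon$ of this inverse for large $t$.

Given parameters $h,\lambda,\eta$, put $\bU(\kappa,w)=U_{\lambda/h}(A(\kappa,w))$, $P=P(\eta D_{T_h})$ and $k=P-P_\infty$. Let $H$ act trivially on $\cK(\Fock)$. Write $f\bU$ for the function $w\mapsto f(w)\otimes\bU(\cdot,w)$. By proposition \ref{kernels}.b), the map $f\mapsto f\bU$ preserves products, adjoints and the relations $p_!(g)=p'_!(g)$. It also preserves pointwise norms. So it defines a $*$-homomorphism from $B\rtimes H$ to the multipliers of $(B_Z\otimes\cK(\Fock))\rtimes H$. Put
$$F=(f\bU)\,k\,\big(1+(f'\bU)P_\infty\big).$$

We take $h=h_0/(1+t)$, and we let $(\lambda,\eta)$ run along the broken line
$$(0,1)\longrightarrow(0,h)\longrightarrow(\lambda_0,h),$$
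where $\lambda_0$ and $h_0$ are positive constants. Since $k$ is compact and norm continuous in the parameters, $F$ is an element of $\cP(B_Z[0,1])$. At the starting point we have $k=p_0$, $\bU p_0=p_0=p_0\bU$ and $p_0P_\infty=0$, so that $F=f\otimes p_0$.

\begin{description}
\item[Claim 1.] If $\lambda_0$ and $h_0$ are small, then $F$ is a precycle.
\item[Claim 2.] There is $R$ such that, at the end point, every product of values of $F$ and $F^*$ tends to $0$ uniformly on the set where $\kappa(0,w_1\cdots w_n)\ge R$.
\end{description}

\emph{Proof of Claim 1.} Put $a=Q(f_t\bU)$ and $a'=Q(f'_t\bU)$. By lemma \ref{bott}.a), and since $\|\lambda\,\cl(b)\|=\lambda\|b\|$, the commutators $[\bU(\kappa,w),P]$ are as small as we like, for $w$ in the supports of $f$ and $f'$, once $\lambda_0$ and $h_0$ are small. As $f$ and $f'$ are uniformly bounded, we can thus ensure that $\|[a,P]\|$ and $\|[a',P]\|$ are at most $\varepsilon$ for all $t$. Now
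$$(1+aP)(1+a'P)=1+(a+a'+aa')P+a[P,a']P,$$
and similarly in the other order. So for large $t$, $1+aP$ has an inverse bounded in terms of $L$. The same holds for $1+a'P_\infty$, since $P_\infty$ commutes with $a$ and $a'$. Finally
$$1+Q(F_t)=(1+aP)(1+a'P_\infty)-(a+a'+aa')P_\infty,$$
and the last term has norm at most $(1+L)\varepsilon$.

\emph{Proof of Claim 2.} Each term in a value of $F$ or $F^*$ contains exactly one factor $k$. The grading commutes with $\bU$ and anticommutes with $\cD_h$. So a product of $n$ values is a finite sum of terms, each of which is a bounded coefficient times
$$\bU(v_0)\,\phi_1(\cD_h)\,\bU(v_1)\cdots\phi_n(\cD_h)\,\bU(v_n)\,\epsilon^i .$$
Here the base points are omitted, the $\phi_j$ are supported in $[-1,1]$, and $v_0\cdots v_n=w_1\cdots w_n$, some of the words $v_j$ being possibly empty. The words $v_0$ and $v_n$ stay in a compact set independent of $n$. So the corresponding isometries move $0$ by at most a constant $R_0$. If $\kappa(0,w_1\cdots w_n)\ge R:=(2R_0+4/\lambda_0)^2$, then the isometry of $v_1\cdots v_{n-1}$ moves $0$ by at least $4/\lambda_0$. Lemma \ref{bott}.b), applied to the isometries of the words $v_1\cdots v_j$, gives the claim.

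\medskip Now put $\tilde f_t=\sigma^*_{\tau(t)}\circ F_t$, with $\tau(t)$ growing fast. By lemma \ref{asym} this is a precycle over $B[0,1]$. After correction by a null element, it starts at $f\otimes p_0$.

Let $\chi:\R\to[0,1]$ be continuous, equal to $0$ below $R$ and to $1$ above $R+1$. Let $\Pi_t$ be a product of values of $F$ and $F^*$ at the end point, and put $w=w_1\cdots w_n$. Claim 2 says that $\chi(\kappa(0,w))\,\Pi_t\to0$. So for fast $\tau(t)$, the corresponding product $\tilde\Pi_t$ for $\tilde f$ satisfies
$$\chi\big(\sigma_{\tau(t)}(x)(0,w)\big)\,(\tilde\Pi_t)_x\to0\quad\hbox{uniformly.}$$
Choose $r$ with $\rho(r)\ge R+2$. By (\ref{lower}), the scalar factor equals $1$ for large $t$ wherever $|q(x,w)|\ge r$. Hence the end point of $\tilde f$ is $r$-proper.

Finally, assume that $\pi(f)$ is proper. Along the whole path, a product of values of $\pi(F)$ and $\pi(F)^*$ is a finite sum of products of values of elements of $\langle\pi(f)\rangle$, tensored with contractions. So $\pi(F)$ is proper. As $\pi$ asymptotically commutes with $\sigma^*$, lemma \ref{asym} shows that $\pi(\tilde f)$ is proper for fast $\tau(t)$.
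\end{proof}

With $Y=M$ and proposition \ref{amen}, the next result gives theorem \ref{B}.

\begin{theorem}\label{iso}
Let $Y\subset M$ be closed and saturated, and assume that $H_Y$ has the Haagerup property. Then $\mu:\Kt_*(H;B)\to K_*(B\rtimes H)$ is an isomorphism for every $H$-algebra $B$ supported on $Y$.
\end{theorem}
\begin{proof}
It is enough to treat degree $1$. By lemma \ref{pre}, every class in $K_1(B\rtimes H)$ comes from a precycle. By proposition \ref{key}, it comes from a cycle.

Let $f^0$ and $f^1$ be cycles with the same image. By lemma \ref{pre}, they are the ends of a precycle $f$ over $B[0,1]$. Apply proposition \ref{key} to $f$ and to the two evaluations $B[0,1]\to B$. We get a square of precycles, one side of which is $f\otimes p_0$. The other three sides are homotopies of cycles, and they join $f^0\otimes p_0$ to $f^1\otimes p_0$.
\end{proof}

\section{The assembly map of a Hausdorff Lie groupoid}

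Let $Y$ be a closed saturated submanifold of $M$. Assume that $G=H_Y$ is a Hausdorff Lie groupoid, whose charts are restrictions of minimal bi-submersions. This holds if $Y$ is a compact leaf \cite{De2}. It also holds for $Y=M$ if $\cF$ is almost regular \cite{De1} and $H$ is Hausdorff.

The $H$-algebras supported on $Y$ are then the $G$-algebras, and $B\rtimes H=B\rtimes G$. Fix a smooth Haar system. As in remark \ref{rems}.d), we may regard cycles as paths in $C_c(G;\tgt^*B\otimes\cK)$. The sets of bounded length are the relatively compact subsets of $G$.

\subsection{The classical assembly map}

For a compact set $K\subset G$, let $Z_K$ be the space of probability measures $\nu$ on the fibres $G^y$ such that $\gamma^{-1}\gamma'\in K$ for all $\gamma,\gamma'\in\supp\nu$. It is a proper cocompact $G$-space. Every proper cocompact $G$-space maps to some $Z_K$, and two such maps are linearly homotopic in a larger one. So the classical left hand side \cite{LG,Tu1} is
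$$RK_*(B)=\varinjlim_K KK^G_*(C_0(Z_K),B).$$
For $Z=Z_K$, choose $c_Z\in C_c(Z)$ with $c_Z\ge0$ and $\int\gamma(c_Z^2)\,d\gamma=1$. Put $e_Z(\gamma)=c_Z\,\gamma(c_Z)$. The classical assembly map is descent, followed by pairing with the projection $e_Z$.

We use two facts from Oyono-Oyono's appendix to \cite{La}; see also \cite[\S1.1]{BP}.
\begin{description}
\item[(K1)] If a surjection has an equivariant completely positive contractive section, its kernel is $KK^G$-equivalent to its mapping cone. So the surjection is a $KK^G$-equivalence if its kernel is equivariantly contractible.
\item[(K2)] Every element of $KK^G(B,B')$ is a product of classes of morphisms and of inverses of such classes.
\end{description}

Let $S=C_0(\mathbb T\setminus\{1\})$, generated by the function $z:\zeta\mapsto\zeta-1$. The constant path $z\otimes e_Z$ is a cycle over $S\otimes C_0(Z)$, because a product of its values contains the factor $c_Z\cdot(\gamma_1\cdots\gamma_n)(c_Z)$. An odd Kasparov module on $E$, representing $y\in KK^G_1(C_0(Z),B)$, defines an equivariant extension of $C_0(Z)$ by $\cK(E)$. Let $\partial$ be its connecting map from theorem \ref{exact}, and put
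$$\Lambda(y)=\partial[z\otimes e_Z]\in\Kt_1(H;\cK(E))\longrightarrow\Kt_1(H;B).$$
This defines a natural homomorphism $\Lambda:RK_1(B)\to\Kt_1(H;B)$. Since $\mu$ commutes with $\partial$, the composite $\mu\Lambda$ is the classical assembly map. Let $\mathfrak b_Z\in KK_1^G(C_0(Z),S\otimes C_0(Z))$ be the invertible class of the cone extension, oriented so that $\Lambda(\mathfrak b_Z)=[z\otimes e_Z]$.

\begin{theorem}\label{compare}
The map $\Lambda$ is an isomorphism for every $G$-algebra $B$.
\end{theorem}

This is theorem \ref{A}.c). To construct an inverse, we recover from a cycle an asymptotic action of some $C_0(Z_K)$.

\subsection{From cycles to Kasparov classes}

Let $f$ be a cycle. We absorb $\cK$ into $B$ and put $E=L^2(G;B)$, with fibres $L^2(G^y)\otimes B_y$. Let $T_t$ be the invariant operator on $E$ with kernel $(\eta,\eta')\mapsto\alpha_\eta(f_t(\eta^{-1}\eta'))$. Functions on $G$ act on $E$ by multiplication. Fix $c\in C_c(G)$ with $c\ge0$ and $\int\gamma(c^2)\,d\gamma=1$.

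If an operator $a$ satisfies $a=\chi a\chi$ for some real $\chi\in C_c(G)$, then $\int\gamma(a)\,d\gamma$ is an invariant operator, and
\begin{equation}\label{avg}
\Big\|\int\gamma(a)\,d\gamma\Big\|\le\|a\|\,\Big\|\int\gamma(\chi^2)\,d\gamma\Big\|.
\end{equation}

\begin{definition}
A \emph{labelling} of $f$ is a path $(e_t)$ of positive contractions on $E$ such that:
\begin{enumerate}
\item $(t,w)\mapsto\alpha_w(e_t)$ is norm continuous, and $\chi e_t=e_t$ for a fixed $\chi\in C_c(G)$;
\item $(1-e_t)c\to0$;
\item $\alpha_w(e_t)$ asymptotically commutes with $T_t$, with $e_t$ and with each $h\in C_0(G)$, uniformly for $w$ in compact sets.
\end{enumerate}
\end{definition}

\begin{lemma}\label{label}
Every cycle has a labelling, and any two labellings are homotopic.
\end{lemma}
\begin{proof}
Let $\cS\subset C_b([0,\infty);\cL(E))$ be the $C^*$-algebra generated by $T$ and $C_0(G)$. It is separable, and $\W$ acts continuously on it. Let $\bar\cS$ be its image modulo $C_0$, and let $J\subset\bar\cS$ be the ideal generated by $c$.

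Suppose that $f$ is $r$-proper, and let $\chi_0\in C_c(G;[0,1])$ equal $1$ on $(\supp c)\{\gamma;\,|\gamma|<r\}$. If $X$ is a word in $T$, $T^*$ and elements of $C_0(G)$, then $(1-\chi_0)X_tc\to0$ by properness and the Schur test. Hence $\chi_0a=a$ for all $a\in J$.

Choose inductively a quasicentral approximate unit $(a_j)$ of $J$ such that $\|[a_j,\alpha_w(a_i)]\|\le2^{-j}$ for $i<j$ and $w\in C_j$. Here $(C_j)$ is a symmetric compact exhaustion of $\W$. Put $a(n)=\frac1n\sum_{n<j\le2n}a_j$. For $|n-n'|\le1$, the commutator $[\alpha_w(a(n)),a(n')]$ is an average of $nn'$ terms, of which only the $O(n)$ diagonal ones need not be small. So it tends to $0$.

Lift the $a(n)$ to positive contractions in $\chi_0\cS\chi_0$, and interpolate linearly to get elements $a(\tau)$. Then $e_t=a(\tau(t))_t$ is a labelling, provided $\tau(t)\to\infty$ slowly enough.

If $e'$ is any labelling, then $\alpha_w(e')$ asymptotically commutes with each element of $\cS$. So it does with $e$, if $\tau(t)$ is slow enough. The segment from $e$ to $e'$ is then a homotopy of labellings. The same $e$ can be used for two given labellings.
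\end{proof}

Fix a labelling. We have $e_t\ge\|c\|^{-2}e_t^{1/2}c^2e_t^{1/2}$, and $e_t^{1/2}c^2e_t^{1/2}-c^2\to0$. By (\ref{avg}), the invariant operator $N_t=\int\gamma(e_t)\,d\gamma$ is therefore bounded below for large $t$. It asymptotically commutes with $T_t$, $\alpha_w(e_t)$ and $C_0(G)$. After a shift in $t$, we may assume that $N_t$ and $1+T_t$ are invertible for all $t$. Let $u_t$ be the unitary part of $1+T_t$, and put
$$v_t=e_t^{1/2}N_t^{-1/2},\qquad M_t(h)=\int h(\gamma)\,\gamma(v_t^*v_t)\,d\gamma\quad(h\in C_c(G)).$$
Note that $\int\gamma(v_t^*v_t)\,d\gamma=1$.

Modulo $C_0$, the $M(h)$ commute with each other, with $T$ and with $C_0(G)$. Let $K$ be a compact set containing the units and all $\gamma$ with $\chi\,\gamma(\chi)\ne0$. Then, modulo $C_0$,
\begin{itemize}
\item $M(h)M(h')=0$ if $h'$ vanishes on $(\supp h)K$;
\item $M(h)M(h')=M(h)$ if $h'=1$ on $(\supp h)K$.
\end{itemize}
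So every character of the algebra generated by the $M(h)$ is given by a measure $\nu\in Z_K$. We get an equivariant homomorphism
$$\phi:C_0(Z_K)\to C_b([0,\infty);\cL(E))/C_0$$
which sends the function $\nu\mapsto\nu(h)$ to $M(h)$.

\begin{lemma}\label{cp}
Let $K'$ be a compact neighbourhood of $K$, and put $Z=Z_{K'}$. The homomorphism $g\otimes h\mapsto g(u)\,\phi(h|_{Z_K})$ lifts to an equivariant completely positive contraction $\Psi:S\otimes C_0(Z)\to C_b([0,\infty);\cK(E))$.
\end{lemma}
\begin{proof}
Let $\chi_1:G\to[0,1]$ be continuous, equal to $1$ on $K$ and supported in $K'$. For $\gamma_1,\dots,\gamma_n\in G^y$, put $V=\gamma_n(v_t)\cdots\gamma_1(v_t)$, so that $\int V^*V\,d\gamma_1\cdots d\gamma_n=1$. Define
$$\Psi^n_t(g\otimes h)=\int h\Big(\frac1n\sum_i\delta_{\gamma_i}\Big)\prod_{i,j}\chi_1(\gamma_i^{-1}\gamma_j)\ V^*g(u_t)V\ d\gamma_1\cdots d\gamma_n .$$
This is an equivariant completely positive contraction. Its values are compact, because $g(u_t)C_0(G)\subset\cK(E)$. For fixed $n$, the factors in the integrand asymptotically commute. Approximating the scalar factor by sums of product functions, we find modulo $C_0$
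$$\Psi^n(g\otimes h)=g(u)\,\phi(h_n),\qquad h_n(\nu)=\int h\Big(\frac1n\sum_i\delta_{\gamma_i}\Big)\,d\nu^{\otimes n}.$$
By the law of large numbers, $h_n\to h$ uniformly on $Z_K$. It remains to interpolate linearly between the $\Psi^n_t$, letting $n$ tend to infinity slowly with $t$.
\end{proof}

Put $A=S\otimes C_0(Z)$, and let $A_\Psi$ be the algebra of (\ref{ext}). By lemma \ref{cp} and (K1), the map $A_\Psi\to A$ is a $KK^G$-equivalence. We define $\Theta(f)\in RK_1(B)$ to be the image of $\mathfrak b_Z$ under
$$RK_1(A)\stackrel{\simeq}{\longleftarrow}RK_1(A_\Psi)\stackrel{\ev_0}{\longrightarrow}RK_1(\cK(E))\longrightarrow RK_1(B).$$
This class does not change if we enlarge $K$ and $K'$, or shift $t$. By lemma \ref{label} it does not depend on the labelling. A labelling can be constructed over the unitization $B+C(Y)$, and can then be pushed forward along any morphism $B\to B'$. So $\Theta$ is natural in $B$. In particular $\Theta(f)$ depends only on the homotopy class of $f$.

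\subsection{Proof of the comparison theorem}

We prove the following two statements.
\begin{description}
\item[Claim 1.] $\Lambda\Theta[f]=[f]$ for every cycle $f$.
\item[Claim 2.] $\Theta\Lambda(y)=y$ for every $y\in RK_1(B)$.
\end{description}

\emph{Proof of Claim 1.} By theorem \ref{exact}, the class $[z\otimes e_Z]$ has a unique lift to $\Kt_1(H;A_\Psi)$. This lift is represented by the cycle $t\mapsto(\tau\mapsto\Psi_{\max(t,\tau)}(z\otimes e_Z))$. By naturality of $\Lambda$, the class $\Lambda\Theta[f]$ is thus represented by $\Psi_t(z\otimes e_Z)$. Up to a null element, this is
\begin{equation}\label{LT}
\gamma\longmapsto d_t\,(u_t-1)\,\gamma(d_t),
\end{equation}
where $d$ is a self-adjoint lift of $\phi(c_Z)$. We take $d$ in the algebra generated by the paths $M(h)$, cut down on both sides by a function in $C_c(G)$.

If $h=1$ on a large compact set, then $cM(h)=c$ modulo $C_0$. Together with $\int\gamma(c_Z^2)\,d\gamma=1$, this shows that the invariant operator $X_t=\int\gamma(d_t^2)\,d\gamma-1$ satisfies $cX_t\to0$. Since $X_t=\int\gamma(c^2X_t)\,d\gamma$, estimate (\ref{avg}) gives $X_t\to0$.

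For $g\in\langle f\rangle$, let $T^g$ be the corresponding invariant operator. Put $c_1=c$ and $c_2=d$, and let $c_0$ denote evaluation at the unit of $G^y$. Define
$$\iota_{ij}(g)(\gamma)=c_i\,T^g\,\gamma(c_j)^*.$$
These make sense because $T^g$ has a bounded continuous kernel. For instance $\iota_{00}(g)=g$, and $\iota_{10}(g)(\gamma)$ is the vector $\eta\mapsto c(\eta)\alpha_\eta(g(\eta^{-1}\gamma))$. Since $\int\gamma(c^2)\,d\gamma=1$ and $X_t\to0$, the two arrays
$$(\iota_{ij})_{i,j\in\{0,1\}}\qquad\hbox{and}\qquad(\iota_{ij})_{i,j\in\{1,2\}}$$
define $*$-homomorphisms, modulo null elements, from $M_2(\langle f\rangle)$ to $\cP(\cK(B\oplus E))$ and to $\cP(\cK(E\oplus E))$. A $C^*$-seminorm on a matrix algebra is determined by its restriction to a corner. So the first map, and then the second, extends to the closure of $\langle f\rangle$ in $\cQ(B)$.

Both maps have proper range. For the first, a product of values is an integral of products of values of $f$ and $f^*$. These are taken along chains which start within bounded distance of the unit and end within bounded distance of $\gamma_1\cdots\gamma_n$. For the second, we write $d=\chi'd\chi'$ with $\chi'\in C_c(G)$, move all the translates of $d$ to the right, and argue in the same way.

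Rotating the corners and using remarks \ref{rems}.b) and c), we get
$$[f]=[\iota_{11}(f)]=[\iota_{22}(f)].$$
Finally, (\ref{LT}) is a uniform limit of cycles $\iota_{22}(g)$, where $1+g$ approximates the unitary part of $1+f$. These cycles have a common compact support, so together with (\ref{LT}) they form a proper set. Hence (\ref{LT}) has the same class as $\iota_{22}(f)$.

\medskip\emph{Proof of Claim 2.} The map $\Theta\Lambda$ commutes with morphisms, and hence with their inverses. By (K2) it commutes with all elements of $KK^G$. Every $y$ is the image of some $\mathfrak b_Z$ under such an element. So it is enough to show that $\Theta(z\otimes e_Z)=\mathfrak b_Z$.

Here $B=S\otimes C_0(Z)$ and $T=zp$, where $p$ is the projection onto the invariant unit vector $(\eta,\nu)\mapsto c_Z(\eta^{-1}\nu)$. Thus $pE\simeq B$ equivariantly, and $g(u)=gp$ for $g\in S$. Choose compactly supported functions with values in $[0,1]$ as follows: $c'$ on $Z$, equal to $1$ on $\supp c_Z$; $\chi_G$ on $G$, equal to $1$ on $\supp c$; and $\chi_Z$ on $Z$, equal to $1$ on $(\supp c)(\supp c')$. Let $e$ be multiplication by the function
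$$e(\eta,\nu)=c'(\eta^{-1}\nu)\,\chi_Z(\nu)+\big(1-c'(\eta^{-1}\nu)\big)\,\chi_G(\eta).$$
Then $ec=c$ and $ep=pe=\chi_Zp$, so $e$ is a constant labelling.

Let $\lambda(\nu)$ be the measure $\chi_Z(\gamma^{-1}\nu)\,d\gamma$, normalized to have mass $1$. This defines an equivariant map $\lambda$ from $Z$ to some $Z_{K'}$. For our labelling, $\Psi$ is asymptotic to the morphism $g\otimes h\mapsto(g\otimes(h\circ\lambda))\,p$. Hence $\Theta(z\otimes e_Z)=\lambda_*(\mathfrak b_Z)$. Since $\lambda$ is linearly homotopic to the inclusion, this equals $\mathfrak b_Z$ in the inductive limit.\hfill$\square$

\begin{remark}\label{scope}
The proof applies to any Hausdorff Lie groupoid $G$ with connected fibres over a compact manifold, possibly with boundary, when $q$ is defined by generators of its algebroid. Let $Y\subset M$ be locally closed and saturated. Suppose that $H_Y$, with its generators, is the restriction of such a $G$ to a saturated open set. Then the cycles over $C_0(Y)$ are the same for $H$ and for $G$. So $\Kt_*(H;C_0(Y))$ is the classical left hand side of $G$ with coefficients in $C_0(Y)$.

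In example \ref{exs}.c), this applies to $\R^2\setminus\{0\}$, with $G$ the $b$-groupoid of a closed annulus. The terms which the three leaves contribute to the exact sequences of theorem \ref{exact} are then all classical.

We do not prove such an identification for an arbitrary non-compact stratum. Nor do we compare $\Kt$ with the group of \cite{AS4} beyond the amenable case, where both are isomorphic to $K_*(C^*(M,\cF))$.
\end{remark}

\begin{remark}
Some hypothesis is needed in theorem \ref{B}. Let $SL(3,\R)$ act on $\R P^3\supset\R^3$, and let $B=\C$ be supported at the origin. By theorem \ref{compare}, $\mu$ is the assembly map of $SL(3,\R)$ into the $K$-theory of its full $C^*$-algebra. Its image misses the class of the Kazhdan projection.
\end{remark}

\end{document}
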